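# The flow–cut gap of planar and minor-free digraphs is logarithmic, up to log log factors

Claude

*Autonomous unpublished manuscript*

## Abstract

Fix $h\ge5$. We prove that the worst-case ratio between the minimum multicut and the maximum multiflow in $K_h$-minor-free digraphs with $k$ source–sink pairs lies between $\Omega(\log k/\log\log k)$ and $O(\log k\log\log k)$.

The upper bound is the first polylogarithmic bound for minor-free digraphs. It also improves the $O(\log^2 n)$ bound known for planar digraphs, and it is achieved by a randomized polynomial-time algorithm. The lower bound holds for acyclic planar digraphs of treewidth three, so it rules out a constant gap for both planar and bounded-treewidth digraphs.

The same decomposition gives reachability labels and $(1+\varepsilon)$-approximate distance labels of polylogarithmic size for minor-free digraphs.

## 1. Introduction

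Let $G$ be an $n$-vertex digraph with capacities on its arcs or vertices, and let $(s_1,t_1),\dots,(s_k,t_k)$ be ordered pairs of vertices. A *multicut* is a set of arcs (or vertices) that meets every directed $s_j$–$t_j$ path, for every $j$. The *multicut gap* is the minimum capacity of a multicut divided by the maximum total flow that can be routed between the pairs. By duality, it is the integrality gap of the standard linear program.

Suppose the pairs also have demands. The *sparsity* of a set of arcs (or vertices) is its capacity divided by the total demand that its removal disconnects. The *sparsest-cut gap* is the minimum sparsity divided by the maximum concurrent flow.

Planarity, minors, treewidth and components of a digraph refer to its underlying undirected graph.

### Previous results

In undirected graphs the multicut gap is $\Theta(\log k)$ [GVY], and it is $O_h(1)$ when $K_h$ is excluded as a minor [KPR]. In general digraphs it can be arbitrarily close to $k$ [SSZ]. In terms of $n$ it lies between $\tilde\Omega(n^{1/7})$ [CK] and $n^{1/3+o(1)}$ [BS]. The following bounds are known for structured digraphs.

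- **Planar digraphs.** Kawarabayashi and Sidiropoulos [KS] proved that the multicut gap is $O(\log^2n)$ and the sparsest-cut gap is $O(\log^3n)$. Chekuri and Jain [CJ] extended both bounds to vertex capacities.
- **Bounded treewidth.** The multicut gap [MSS] and the sparsest-cut gap [AF] are $O(\log n)$.
- **Treewidth two, or bounded pathwidth.** The multicut gap is $O(1)$ [SSS].

Chekuri and Jain [CJ, §4] ask whether the planar bounds can be improved, note that constant gaps have not been ruled out, and propose extending the results to minor-free digraphs. We settle these three questions about the gap.

### New results

Throughout, $h$ is fixed, $k\ge4$, and $O_h(\cdot)$ hides a factor depending only on $h$.

**Theorem 1.** In $K_h$-minor-free digraphs with arc or vertex capacities, the multicut gap is $O_h(\log k\log\log k)$ and the sparsest-cut gap is $O_h(\log n\log k\log\log k)$. Randomized polynomial-time algorithms achieve these approximation ratios in expectation.

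**Theorem 2.** For every integer $b\ge2$ there is an acyclic planar instance of treewidth at most $3$, with at most $4b^b$ vertices and at most $b^b$ pairs, in which both gaps are at least $b/2$. Hence both worst-case gaps are $\Omega(\log k/\log\log k)$ and $\Omega(\log n/\log\log n)$.

So the multicut gap is $(\log k)^{1+o(1)}$ for planar digraphs, and for $K_h$-minor-free digraphs with any fixed $h\ge5$. Theorem 2 also shows that the constant bound of [SSS] stops at treewidth two, and that the bounds of [MSS, AF] are optimal up to a factor $O(\log\log n)$.

A factor $O((\log\log k)^2)$ remains between our multicut bounds, and a further logarithmic factor remains for sparsest cut. Theorem 2 bounds the integrality gap; it is not a hardness result.

Our decomposition also extends Thorup's labeling schemes for planar digraphs [Tho].

**Theorem 3.** For $K_h$-minor-free digraphs one can construct in polynomial time:

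1. reachability labels of $O_h(\log^2n)$ bits;
2. $(1+\varepsilon)$-approximate distance labels of $O_h(\varepsilon^{-1}\log n\log(nN))$ words, for integer arc lengths in $[1,N]$ and $0<\varepsilon\le1$. A word has $O(\log(nN))$ bits.

A query takes time linear in the number of words in the two labels.

These labels form oracles with near-linear space and polylogarithmic query time. To my knowledge, the best previous oracles with such query time for minor-free digraphs use $n^{2-\Theta(1/h)}$ space [LW, KZ]. The best previous labels come from vertex separators and have size $\tilde O_h(\sqrt n)$ [GPPR]. The undirected case is due to Abraham and Gavoille [AG].

### Method

We start from an idea that Cohen-Addad, Filtser, Klein and Le [CFKL] used for spanners and embeddings of undirected graphs. To separate a planar graph with a vortex by short paths, they grow a shortest-path tree from all the vortex vertices at once. Each tree path then meets the vortex only at its root, and a separator consists of a few tree paths and a few vortex bags. Related devices appear in [AG, DMW].

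This argument depends on the choice of roots, not on the metric. We show that in every minor-free graph the apices and roots can be fixed first, after which *every* spanning forest with those roots yields a separator (Section 3). We may therefore grow the forest from the vortices by Thorup's alternating forward and backward search. This gives a separator that locally consists of a bounded number of short directed paths (Section 4).

The second ingredient cuts all source–sink paths that meet a given short directed path, at a loss of $O(\log\log k)$ (Section 5). The corresponding loss in [KS, CJ] is $O(\log n)$. The lower bound (Section 7) can be read independently.

## 2. Preliminaries

A *dipath* is a directed path, possibly a single vertex. We work with vertex lengths $x_v\ge0$. The length of a dipath is the sum of the lengths of all its vertices, including its ends.

We write $d(X,v)$ for the minimum length of a dipath from a vertex of $X$ to $v$, or $\infty$ if there is none. The notation $d(u,v)$ and $d(u,Y)$ is analogous. For every arc $uv$,
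$$d(X,v)-x_v\le d(X,u).\tag{1}$$

Arc lengths and capacities reduce to vertex ones: subdivide every arc, and give the original vertices length $0$ and infinite capacity. We may assume $h\ge4$, so subdivision creates no $K_h$ minor.

The *torso* of a bag $B$ in a tree decomposition of $G$ is $G[B]$ with a clique added on the intersection of $B$ with each neighbouring bag. We use the structure theorem of Robertson and Seymour [RS]. For fixed $h$, the decomposition is computable in polynomial time [DHK, GKR].

**Structure theorem.** For every $h$ there is a $\gamma$ such that every $K_h$-minor-free graph has a tree decomposition with the following property. Each torso $\Gamma$ has a set $A$ of at most $\gamma$ vertices such that $\Gamma-A=\Gamma_0\cup\Gamma_1\cup\dots\cup\Gamma_\ell$, where $\ell\le\gamma$ and:

- $\Gamma_0$ is embedded in a surface of Euler genus at most $\gamma$, and the *vortices* $\Gamma_1,\dots,\Gamma_\ell$ are pairwise vertex-disjoint.
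- The surface contains $\ell$ disjoint closed discs. The $i$-th disc meets $\Gamma_0$ exactly in the *perimeter vertices* $V(\Gamma_0)\cap V(\Gamma_i)$, which lie on its boundary in the order $p_{i,1},p_{i,2},\dots$.
- $\Gamma_i$ has a path decomposition $(X_{i,1},X_{i,2},\dots)$, with one bag per perimeter vertex, such that $p_{i,j}\in X_{i,j}$ and $|X_{i,j}|\le\gamma$.

## 3. A separator from any forest rooted at the vortices

An *$R$-forest* of a graph is a spanning forest in which each tree contains exactly one vertex of $R$, its root. A *root path* is the forest path from some vertex to its root.

**Lemma 4.** There is a constant $c=c(h)$ with the following property. Let $G$ be a $K_h$-minor-free undirected graph with nonnegative vertex weights of total $\omega$. Then there are a set $A$ of at most $c$ vertices, and a set $R\subseteq V(G)\setminus A$ meeting every component of $G-A$, such that:

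> Every $R$-forest $F$ of $G-A$ has at most $c$ root paths whose deletion from $G-A$ leaves only components of weight at most $\omega/2$.

The sets $A$ and $R$, and the paths for a given $F$, can be found in polynomial time.

*Proof.* **Step 1: choosing $A$ and $R$.** Take the decomposition given by the structure theorem. Like every tree decomposition, it has a bag $B$ such that all components of $G-B$ have weight at most $\omega/2$. Let $\Gamma$ be the torso of $B$, with $A,\Gamma_0,\dots,\Gamma_\ell$ as above. By the definition of a torso:

$(\ast)$ Two vertices of $B$ joined by a path of $G$ with no inner vertex in $B$ are adjacent in $\Gamma$.

Let $R$ consist of all vertices of the vortices, together with one vertex from each component of $G-A$ that contains no vortex vertex. Choose that vertex in $B$ whenever possible.

Now let $F$ be any $R$-forest. We may assume that some component of $G-A$ has weight greater than $\omega/2$. It is unique; let $K$ be its vertex set. By the choice of $B$, the set $K$ meets $B$. Hence all roots in $K$ belong to $B$.

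**Step 2: projecting $F$ onto the surface.** Let $\Pi$ be the set of all perimeter vertices, together with the root in $K$ if $K$ contains no vortex vertex. Form a graph $S$ from the subgraph of $\Gamma_0$ induced by $(V(\Gamma_0)\cap K)\cup\Pi$ by adding all edges $p_{i,j}p_{i,j+1}$ and a new vertex $z$ adjacent to all of $\Pi$.

The Euler genus of $S$ is at most $g=3\gamma$. Indeed, draw the edges $p_{i,j}p_{i,j+1}$ along the disc boundaries. Put a hub in each disc and join it to the perimeter, and attach a pendant hub to the extra root if there is one. Then connect the hubs through at most $\gamma$ new handles and contract them into $z$.

We define a spanning tree $T$ of $S$ rooted at $z$. The parent of each vertex of $\Pi$ is $z$. Any other vertex $v\ne z$ lies in $K$, belongs to no vortex, and is not in $R$. Its parent is the next vertex of $B$ on its root path in $F$. By $(\ast)$, this parent is adjacent to $v$ in $\Gamma-A$. Since $v$ belongs to no vortex, the edge lies in $\Gamma_0$, and hence in $S$.

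Each path of $T$ to $z$ contains at most one perimeter vertex. Its vertices other than $z$ lie on a single root path of $F$.

**Step 3: a tree decomposition of $S$.** We claim that $S$ has a tree decomposition in which every bag is the union of at most $2g+3$ paths of $T$ to $z$. This is the standard tree–cotree argument [Epp, DMW].

Take a cellular embedding of $S$ of Euler genus at most $g$. Add edges, allowing loops and parallel edges, until every face has at most three corners. The duals of the edges outside $T$ form a connected graph on the faces; let $T^*$ be a spanning tree of it. By Euler's formula, the set $E_0$ of edges that are neither in $T$ nor dual to an edge of $T^*$ has size at most $g$. Give each face the bag consisting of the $T$-paths to $z$ from its corners and from the ends of the edges in $E_0$.

Both ends of every edge lie in a common bag. Now fix a vertex $v$, and let $T_v$ be the subtree of $T$ rooted at $v$. If $T_v$ contains an end of an edge of $E_0$, then $v$ is in every bag. Otherwise, $v$ is in the bags of exactly those faces that have a corner in $T_v$. The boundary of a thin neighbourhood of $T_v$ is a closed curve visiting exactly these faces. Apart from one crossing of the parent edge of $v$ (if $v\neq z$), it crosses only edges dual to $T^*$. So these faces are connected in $T^*$, which proves the claim.

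**Step 4: restoring the vortices.** Add $X_{i,j}$ to every bag of Step 3 that contains $p_{i,j}$. Then intersect all bags with $B\cap K$.

The result is a tree decomposition of $\Gamma[B\cap K]$. All its vertices and edges are covered. For a vortex vertex $u$, the vertices $p_{i,j}$ with $u\in X_{i,j}$ form a path in $S$, which includes $u$ if $u$ is a perimeter vertex. Hence the bags containing $u$ form a subtree.

Every vortex vertex is itself a root path of $F$. So each new bag is covered by at most $c=(2g+3)(\gamma+1)$ root paths of $F$.

**Step 5: balancing.** Let $C$ be a component of $G[K]-B$. By $(\ast)$, its neighbours in $K$ form a clique of $\Gamma[B\cap K]$, so some bag contains them all. Assign the weight of $C$ to the node of such a bag. Assign the weight of each vertex of $B\cap K$ to a node whose bag contains it. Choose a node $f$ such that every component of $T^*-f$ receives weight at most $\omega/2$, and let $Y$ be its bag.

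Consider a component $M$ of $G[K]-Y$. If $M$ avoids $B$, its weight is at most $\omega/2$ by the choice of $B$.

Otherwise, $(\ast)$ shows that $M\cap B$ is connected in $\Gamma[B\cap K]-Y$. All bags meeting $M\cap B$ therefore lie in one component of $T^*-f$. Every component $C$ of $G[K]-B$ contained in $M$ has a neighbour in $M\cap B$, so its weight was assigned to that same component. Thus $M$ has weight at most $\omega/2$.

The root paths covering $Y$ prove the lemma. ∎

## 4. Covering a minor-free digraph by short dipaths

The next lemma is Thorup's alternating layering [Tho], started from a set of roots. Randomized and vertex-weighted versions appear in [KS, CJ]. It holds in every digraph.

**Lemma 5.** Let $\alpha>0$, let $D$ be a digraph with all $x_v\le\alpha$, and let $R$ meet every component of $D$. In polynomial time one can sample a partition of $V(D)$ into layers $L_0=R,L_1,L_2,\dots$, an $R$-forest $F$, and a vertex set $Z$ such that:

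- **(a)** each nonempty intersection of a root path with a layer is the vertex set of a dipath of length at most $3\alpha$;
- **(b)** $\Pr[v\in Z]\le4x_v/\alpha$ for every $v$;
- **(c)** every dipath that avoids $Z$, and every dipath of length at most $\alpha$, lies in three consecutive layers.

*Proof.* Write $U_i=L_0\cup\dots\cup L_i$. For odd $i$ and $v\notin U_{i-1}$, let $g_i(v)$ be the minimum total length of the *inner* vertices of a dipath from $U_{i-1}$ to $v$. Choose $r_i$ uniformly from $[\alpha,2\alpha]$, independently of earlier choices, and set
$$L_i=\{v\notin U_{i-1}: g_i(v)\le r_i\}.$$
Put into $Z$ each $v\in L_i$ with $g_i(v)+x_v>r_i$. The parent of $v\in L_i$ is its predecessor in the shortest-path forest defining $g_i$. This parent lies in $U_i$.

For even $i\ge2$, do the same with all arcs reversed. Every neighbour of $U_i$ lies in $U_{i+2}$, so all vertices are placed within $2|V(D)|$ steps.

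(a) Layer indices never increase towards the root. So a root path meets $L_0$ in one vertex, and meets any other layer in a subpath of that layer's shortest-path forest. This subpath is directed and has length at most $2\alpha+\alpha$.

(b) Call an odd step $i$ *dangerous* for $v$ if $v\notin U_{i-1}$ and $g_i(v)\le2\alpha$. Among odd steps, only dangerous ones can put $v$ into $Z$. Conditioned on the past, each does so with probability at most $x_v/\alpha$.

Let $i$ be the first dangerous step, and suppose $v\notin U_{i+1}$. Take a dipath realizing $g_i(v)$, and let $u$ be its first vertex outside $U_{i+1}$. Since $u\notin U_i$, the inner vertices before $u$ have total length greater than $\alpha$. The subpath starting at the predecessor of $u$ shows that $g_{i+2}(v)\le\alpha$, so $v\in U_{i+2}$.

Thus at most two odd steps are dangerous. The same holds for even steps, which gives (b).

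(c) Let $P$ be such a dipath, let $L_i$ be the lowest layer it meets, and let $w\in P\cap L_i$. Take the odd $j\in\{i+1,i+2\}$. Suppose that $P$ leaves $U_j$ after $w$, for the first time along the arc $uv$. There are three cases.

- If $P$ has length at most $\alpha$, then $g_j(v)\le\alpha\le r_j$.
- If $u\in U_{j-1}$, then $g_j(v)=0$.
- If $u\in L_j\setminus Z$, then $g_j(v)\le g_j(u)+x_u\le r_j$.

Each case contradicts $v\notin U_j$. So the part of $P$ after $w$ lies in $U_{i+2}$. The even index in $\{i+1,i+2\}$ handles the part before $w$ in the same way. ∎

**Theorem 6 (dipath cover).** Let $G$ be a $K_h$-minor-free digraph with all $x_v\le\alpha$, in which at most $k$ vertices are marked as terminals. In polynomial time one can sample a vertex set $Z$ and a family $\mathcal F$ of pairs $(Q,W)$, where $W\subseteq V(G)$ and $Q$ is a dipath in $G[W]$ of length at most $3\alpha$, such that:

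- **(a)** each vertex lies in $W$ for $O_h(\log k)$ pairs $(Q,W)\in\mathcal F$;
- **(b)** $\Pr[v\in Z]\le O(\log k)\,x_v/\alpha$ for every $v$;
- **(c)** if a dipath $P$ contains a terminal, and either avoids $Z$ or has length at most $\alpha$, then for some $(Q,W)\in\mathcal F$ it lies in $W$ and meets $Q$.

*Proof.* We recurse on induced subgraphs $D$, starting with $G$ and stopping when $D$ has no terminal. A call does the following.

1. Apply Lemma 4 to $D$, with weight $1$ on terminals and $0$ elsewhere, to obtain $A$ and $R$.
2. Apply Lemma 5 to $D-A$ and $R$, obtaining layers and a forest $F$. Add its random vertex set to $Z$.
3. Take the at most $c$ root paths of $F$ given by Lemma 4.
4. For each $a\in A$, output $(a,V(D))$. For each chosen root path and each layer $L_i$ that it meets, say in the dipath $Q$, output $(Q,\,L_{i-2}\cup\dots\cup L_{i+2})$. Layers with indices out of range are empty.
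5. Delete $A$ and the chosen root paths from $D$, and recurse on the components.

The layers are discarded after each call, so the subgraphs at one recursion level are disjoint. There are at most $1+\log_2k$ levels. At each level, a vertex lies in at most $c+5c$ output sets. Conditioned on the earlier levels, it enters $Z$ with probability at most $4x_v/\alpha$. This proves (a) and (b).

For (c), take the deepest call whose subgraph $D$ contains $P$. Since $P$ is connected and contains a terminal, it meets the set deleted in step 5. If it meets $A$, we are done. Otherwise $P$ lies in $D-A$ and meets an output dipath $Q\subseteq L_i$. By Lemma 5(c), it lies in $L_{i-2}\cup\dots\cup L_{i+2}$. ∎

## 5. Cutting around one dipath

The results of this section hold in arbitrary digraphs. Put $H=\lceil\log_2(k+1)\rceil$.

**Lemma 7 (nested sources).** Let $X_1\supseteq X_2\supseteq\dots\supseteq X_k$ be vertex sets, and let $\rho>0$. In polynomial time one can sample a vertex set $Z$ such that:

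- for each $i$, the set $Z$ meets every dipath from $X_i$ to a vertex $y$ with $d(X_i,y)\ge\rho$;
- $\Pr[v\in Z]\le8\ln(H+1)\,x_v/\rho$ for every $v$.

In the proof, each vertex performs a binary search that may stop early. At each step, the chance of being cut is charged to the chance of stopping, and a search stops only once. This use of truncated exponential radii follows [Bar, AGGNT]. The three-way test resembles the "between thresholds" mechanism of [BSU].

*Proof.* Scale so that $\rho=1$. Define
$$J_i(v)=[\,d(X_i,v)-x_v,\ d(X_i,v)\,],$$
with $J_i(v)=\{\infty\}$ if $v$ is unreachable from $X_i$.

Fix a binary search tree on $\{1,\dots,k\}$ with $H$ levels. Let $\beta=2\ln(H+1)$. For each node $i$, independently sample $r_i\in(0,\tfrac12)$ with distribution function
$$\Phi(t)=\frac{e^{\beta t}-1}{H},\qquad 0\le t\le\tfrac12.$$
Its density $\Phi'(t)=\beta(\Phi(t)+1/H)$ is increasing.

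Each vertex $v$ starts at the root. At node $i$, if $J_i(v)$ contains $r_i$ or $1-r_i$, then $v$ enters $Z$ and halts. Otherwise exactly one of the following applies.

- **Near:** $J_i(v)\subseteq[0,r_i)$. The vertex moves to the right child. If there is none, it receives the label $\lambda(v)=i+\frac12$.
- **Middle:** $J_i(v)\subseteq(r_i,1-r_i)$. The vertex halts with label $\lambda(v)=i$.
- **Far:** $J_i(v)\subseteq(1-r_i,\infty]$. The vertex moves to the left child. If there is none, it receives the label $\lambda(v)=i-\frac12$.

A vertex outside $Z$ that visits node $i$ ends with a label greater than, equal to, or less than $i$, according as it is near, middle or far there.

*Labels never decrease along an arc $uv$ with $u,v\notin Z$.* If the two searches have the same outcomes throughout, the labels are equal. Otherwise consider the first node $i$ at which the outcomes differ. By (1), the left end of $J_i(v)$ is at most the right end of $J_i(u)$. So the outcome of $v$ precedes that of $u$ in the order near, middle, far. Hence $\lambda(v)>\lambda(u)$.

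*Separation.* Let $u\in X_i\setminus Z$. For every $p\le i$ we have $0\in J_p(u)$, so $u$ is near at each such node that it visits. Follow the tree path from the root to $i$. Either $u$ halts on this path or leaves it at a node $p>i$, in which case $\lambda(u)\ge p$, or it reaches node $i$ and is near there. In both cases $\lambda(u)>i$.

Symmetrically, let $y\notin Z$ satisfy $d(X_i,y)\ge1$. Then $d(X_p,y)\ge1$ for every $p\ge i$, so $y$ is far at each such node that it visits. Hence $\lambda(y)<i$, and no dipath from $u$ to $y$ avoids $Z$.

*Probability.* Fix $v$, and let $\pi_i$ be the probability that it visits node $i$. This event is independent of $r_i$. Define
$$\tau_i=\max\Bigl\{0,\ \max_{t\in J_i(v)}\min(t,1-t)\Bigr\}\in[0,\tfrac12].$$
A vertex at node $i$ halts there, either in $Z$ or as middle, exactly when $J_i(v)$ meets $[r_i,1-r_i]$. This is equivalent to $r_i\le\tau_i$. The vertex halts at most once and visits at most $H$ nodes, so
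$$\sum_i\pi_i\Phi(\tau_i)\le1,\qquad\sum_i\pi_i\le H.$$
The values of $r_i$ that put $v$ into $Z$ form a subset of $(0,\tau_i]$ of measure at most $2x_v$. Therefore
$$\Pr[v\in Z]\le\sum_i\pi_i\cdot2x_v\,\beta\Bigl(\Phi(\tau_i)+\frac1H\Bigr)\le4\beta x_v.\qquad∎$$

**Lemma 8.** Suppose $d(s_j,t_j)\ge1$ for $j=1,\dots,k$, and let $Q$ be a dipath of length at most $1/3$. In polynomial time one can sample a set $Z_Q$ such that every $s_j$–$t_j$ dipath meeting $Q$ also meets $Z_Q$, and
$$\Pr[v\in Z_Q]\le48\ln(H+1)\,x_v\quad\text{for every }v.$$

*Proof.* For each $j$, split $Q$ into a prefix $Y_j$ and a suffix $X_j$. The suffix starts at the first vertex $q$ with $d(s_j,q)\le1/3$, and is empty if there is no such vertex. By definition, $d(s_j,Y_j)>1/3$.

We also have $d(X_j,t_j)\ge1/3$. Otherwise we could go from $s_j$ to the first vertex of $X_j$, continue along $Q$, and leave for $t_j$, with total length less than $1$.

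The suffixes $X_j$ are nested, and so are the prefixes $Y_j$. Apply Lemma 7 with $\rho=1/3$ to the suffixes in $G$, and to the prefixes in the reverse of $G$. Let $Z_Q$ be the union of the two resulting sets.

An $s_j$–$t_j$ dipath meeting $Q$ contains a dipath from $X_j$ to $t_j$ or a dipath from $s_j$ to $Y_j$. In either case it meets $Z_Q$. ∎

*Remark.* In Linear $k$-Cut [EJTT], one is given ordered terminals $v_1,\dots,v_k$ and must destroy all dipaths from $v_j$ to $v_i$ for $j>i$. Applying Lemma 7 to an optimal fractional solution, with $X_i=\{v_i,\dots,v_k\}$, gives an $O(\log\log k)$-approximation in arbitrary digraphs. Recursive bisection gives $O(\log k)$.

## 6. Proof of Theorem 1

By subdivision, it suffices to treat vertex capacities.

**Multicut.** Let $x$ be a fractional multicut, that is, a length function with $d(s_j,t_j)\ge1$ for all $j$. Set $\alpha=1/9$ and $Z_0=\{v:x_v>\alpha\}$.

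Apply Theorem 6 to $G-Z_0$, with the remaining sources as terminals, to obtain $Z$ and $\mathcal F$. Every $Q$ in $\mathcal F$ has length at most $1/3$. For each $(Q,W)\in\mathcal F$, sample $Z_Q$ by applying Lemma 8 in $G$. Output
$$Z^*=Z_0\ \cup\ Z\ \cup\bigcup_{(Q,W)\in\mathcal F}(Z_Q\cap W).$$

Let $P$ be an $s_j$–$t_j$ dipath avoiding $Z_0\cup Z$. By Theorem 6(c), it lies in some $W$ and meets the corresponding $Q$. By Lemma 8, it meets $Z_Q\cap W$. So $Z^*$ is always a multicut.

Condition on $\mathcal F$ and use Theorem 6(a) to bound the last union. This gives
$$\Pr[v\in Z^*]\le\bigl(9+O(\log k)+O_h(\log k)\ln(H+1)\bigr)x_v=O_h(\log k\log\log k)\,x_v.\tag{2}$$
Taking $x$ to be an optimal fractional multicut proves the first bound.

**Sparsest cut.** We use the standard reduction by distance scales (see [AAC]). Assume that every pair has positive demand and is joined by a dipath; if some pair is not joined, both optima are zero. Let $\phi$ be the maximum concurrent flow. By duality there are lengths $x$ with
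$$\sum_v\operatorname{cap}(v)x_v=\phi,\qquad\sum_j\operatorname{dem}_j\,d(s_j,t_j)=1.$$

For an integer power $\Delta$ of two, let $M_\Delta$ be the total demand of the pairs whose distance lies in $[\Delta,2\Delta)$. Then $\sum_\Delta\Delta M_\Delta\ge1/2$. Define
$$x_v^\Delta=\begin{cases}0&\text{if }x_v<\Delta/(2n),\\ \min(1,\,2x_v/\Delta)&\text{otherwise.}\end{cases}$$
The vertices rounded to zero contribute at most $\Delta/2$ to the length of any dipath. So $x^\Delta$ is a fractional multicut for the pairs at scale $\Delta$. Moreover,
$$\sum_\Delta\Delta x_v^\Delta=\sum_{\Delta\le2nx_v}\min(\Delta,2x_v)=O(\log n)\,x_v.$$
Hence one of the at most $k$ scales with $M_\Delta>0$ satisfies $\sum_v\operatorname{cap}(v)x^\Delta_v\le O(\log n)\,\phi M_\Delta$. Rounding that $x^\Delta$ by (2) proves the second bound. ∎

*Remark.* Apply (2) to all pairs at distance more than $\Delta$, with lengths scaled by $1/\Delta$. This gives random quasipartitions, in the sense of [MSS, KS], with loss $O_h(\log n\log\log n)$.

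## 7. Proof of Theorem 2

**The instance.** Take the complete ordered $b$-ary tree of height $b$, with leaves at height $0$. For each node $u$, create two vertices $u^-$ and $u^+$.

For each leaf $u$, add a *leaf arc* $u^-\to u^+$ of capacity $1$.

For each node $u$ of height $j\ge1$, with children $u_1,\dots,u_b$, add the following *connector arcs*, each of capacity $b^b$:
$$u^-\to u_i^-\quad\text{and}\quad u_i^+\to u^+\quad(1\le i\le b),\qquad u_i^+\to u_{i+1}^-\quad(1\le i<b).$$
The *pair of $u$* is $(u_1^-,u_b^+)$, and its demand is $b^{j-1}$.

Thus the children of $u$ are in parallel between $u^-$ and $u^+$, but in series for the pair of $u$. There are $b^b$ leaf arcs, at most $b^b$ pairs and at most $4b^b$ vertices. The pairs at each height have total demand $b^{b-1}$, so the total demand is $b^b$.

**Structure.** Traverse the tree depth-first, listing $u^-$ on entering $u$ and $u^+$ on leaving it. Every arc goes forward in this order, so the digraph is acyclic.

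Let $G_u$ be the subgraph on the vertices of $u$ and its descendants. We show by induction that its underlying graph, with the edge $u^-u^+$ added, is planar and has treewidth at most $3$. This is clear for a leaf.

For an inner node, draw the path $u_1^-u_1^+\cdots u_b^-u_b^+$ on a line. Put $u^-$ above the line and join it to all $u_i^-$. Put $u^+$ below the line and join it to all $u_i^+$. Draw $u^-u^+$ around one end of the path. This graph is planar. It has treewidth at most $3$, because deleting two vertices leaves a path.

Now glue on the graph for each child $u_i$ along the edge $u_i^-u_i^+$. Gluing along an edge preserves both properties, and the result contains the required graph as a subgraph.

**Flows are small.** Arcs enter $G_u$ only at $u^-$ and leave it only from $u^+$. By induction on the height, every $u^-$–$u^+$ dipath therefore uses a leaf arc of $G_u$.

A dipath from $u_1^-$ to $u_b^+$ stays between these two vertices in the depth-first order. So it crosses each $G_{u_i}$ from $u_i^-$ to $u_i^+$, and uses at least $b$ leaf arcs. The total value of any multiflow is thus at most $b^b/b=b^{b-1}$. In particular, the maximum concurrent flow is at most $1/b$.

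**Cuts are large.** We claim that every arc set $C$ disconnects demand at most $2\operatorname{cap}(C)$. This is clear if $C$ contains a connector arc, so assume that it consists of leaf arcs.

Call a node $u$ *dead* if all leaf arcs of $G_u$ belong to $C$, and *live* otherwise. If $u$ is live, then $u^-$ still reaches $u^+$: descend to an uncut leaf arc, cross it, and ascend. So the pair of a node can be disconnected only if the node has a dead child. We bound the disconnected demand in two parts.

- *Pairs of dead nodes.* There are at most $|C|/b^j$ dead nodes of height $j$, and their pairs have total demand at most $|C|/b$. Summing over the $b$ heights gives at most $|C|$.
- *Disconnected pairs of live nodes.* Charge the demand $b^{j-1}$ of such a pair to the $b^{j-1}$ leaf arcs below a dead child. The chosen children are distinct maximal dead nodes, so their sets of leaves are disjoint. The total is again at most $|C|$.

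This proves the claim. Every cut therefore has sparsity at least $1/2$, and every multicut has capacity at least $b^b/2$. Comparing with the flow bounds shows that both gaps are at least $b/2$. ∎

## 8. Proof of Theorem 3

Given Theorem 6, we follow Thorup's construction [Tho]. All vertices are terminals, and the set $Z$ is not used.

**Reachability.** Apply Theorem 6 with $x\equiv0$ and $\alpha=1$, so that (c) applies to every dipath. For each $(Q,W)$ with $v\in W$, the label of $v$ stores:

- an identifier of the pair;
- the position of the first vertex of $Q$ that $v$ reaches, or $+\infty$;
- the position of the last vertex of $Q$ that reaches $v$, or $-\infty$.

By (c), $u$ reaches $v$ if and only if, for some common identifier, the first position stored by $u$ is at most the last position stored by $v$. By (a), a label has $O_h(\log n)$ entries of $O_h(\log n)$ bits each. A query merges two lists sorted by identifier.

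**Distances.** Keep only a shortest arc among parallel arcs, and subdivide. Let $\alpha$ range over the powers of two in $[1,2nN]$. For each $\alpha$, apply Theorem 6 to the subgraph induced by the vertices of length at most $\alpha$.

Fix an output pair $(Q,W)$. Let $\sigma(q)\in[0,3\alpha]$ be the length of the prefix of $Q$ ending at $q$. For an original vertex $v\in W$, define
$$f_v^{\rm out}(q)=d(v,q)-\sigma(q),\qquad f_v^{\rm in}(q)=\sigma(q)+d(q,v)-x_q,$$
with distances measured in the whole graph. If $q$ equals or precedes $q'$ on $Q$, then $f_u^{\rm out}(q)+f_v^{\rm in}(q')$ is the length of a walk from $u$ to $v$, whenever it is finite.

Scan the vertices $q\in Q$ with $d(v,q)\le\alpha$ in forward order. Keep the first one. After that, keep a vertex whenever its $f_v^{\rm out}$-value is smaller than that of the last kept vertex by more than $\varepsilon\alpha/4$. The values lie in $[-3\alpha,\alpha]$, so $O(1/\varepsilon)$ vertices are kept.

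Do the same for $f_v^{\rm in}$, scanning the vertices with $d(q,v)\le\alpha$ in backward order. These values lie in $[0,4\alpha]$. The label of $v$ stores the identifier of the pair and the kept positions and values. Over all scales and pairs, this takes $O_h(\varepsilon^{-1}\log n\log(nN))$ words.

For $u\ne v$, a query returns the minimum of $f_u^{\rm out}(q)+f_v^{\rm in}(q')$ over common identifiers and kept vertices with $q$ equal to or preceding $q'$. It returns $\infty$ if there are none. Merging the sorted lists while maintaining a running minimum takes linear time. The answer is never below $d(u,v)$.

Suppose $d(u,v)$ is finite, and choose the scale with $d(u,v)\le\alpha<2d(u,v)$. By (c), a shortest $u$–$v$ dipath lies in some $W$ and meets the corresponding $Q$ at a vertex $q^*$. Take the last kept out-vertex of $u$ at or before $q^*$, and the first kept in-vertex of $v$ at or after $q^*$. They give an estimate of at most
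$$f_u^{\rm out}(q^*)+f_v^{\rm in}(q^*)+\varepsilon\alpha/2=d(u,v)+\varepsilon\alpha/2\le(1+\varepsilon)\,d(u,v).\qquad∎$$
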